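\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand\PP{{\mathbb P}^1}
\newcommand\Aa{{\mathbb A}^1}
\newcommand\Gm{{\mathbb G}_m}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\FF{{\mathbb F}}
\newcommand\CO{{\mathcal O}}
\newcommand\CS{{\mathcal S}}
\newcommand\CT{{\mathcal T}}
\newcommand\gp[1]{\langle #1\rangle}

\title{The genera of wildly ramified covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Fix a curve $X$ over an algebraically closed field of characteristic $p$, a non-empty finite set $B\subset X$ and a finite group $G$. We determine, up to finitely many exceptions, the genera of the connected $G$-Galois covers of $X$ which are \'etale outside $B$. They form a finite union of arithmetic progressions, given explicitly in terms of $G$ and the tame covers of $X-B$. For the affine line the answer is purely group-theoretic. For instance, the density of the genera is exactly $2/p$ for every nontrivial $p$-group. For covers of the affine line we also determine the large conductors whose numerator and denominator are prime to $p$.

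2020 Mathematics Subject Classification: 14H30, 14G22, 14G32
\end{abstract}

\section{Introduction.}

Let $X$ be a smooth projective irreducible curve over an algebraically closed field $k$ of characteristic $p>0$. Fix a non-empty finite set $B\subset X$ and a finite group $G$. Let $\mathfrak p$ be the set of genera of the connected $G$-Galois covers of $X$ which are \'etale outside $B$. Tame covers contribute finitely many elements to $\mathfrak p$, but wild covers contribute many more. For $\ZZ/p$-covers of the affine line, the equations $y^p-y=f(x)$ show that $\mathfrak p$ consists of the numbers $(p-1)(j-1)/2$ with $j>0$ and $p\nmid j$.

Pries \cite[Theorem 3.2]{Pr} proved that the last ramification jump of a wild cover can always be increased. She deduced that, if $G$ is a quotient of $\pi_1(X-B)$ of order divisible by $p$, then $\mathfrak p$ contains an arithmetic progression. The resulting lower bound for the density of $\mathfrak p$ is at most $2/|G|$. She expected that it is not optimal, and predicted the value $2/p$ for abelian $p$-groups \cite[Remark 3.5]{Pr}. Later work has concentrated on the smallest element of $\mathfrak p$ for particular groups; see \cite{MP}, \cite{KM} and the survey \cite{HOPS}.

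In this paper we find all large elements of $\mathfrak p$, for every $X$, $B$ and $G$. This is a wild counterpart, with the quotient curve and branch locus fixed, of Kulkarni's theorem \cite{Ku} on the genera of Riemann surfaces with an action of $G$.

The statement needs some terms. A {\it type} is a pair $(P,c)$, where $P\subset G$ is a $p$-group and $c$ is an element of order prime to $p$ which normalizes $P$. A family of types $(P_b,c_b)_{b\in B}$ is {\it admissible} if the classes of the $c_b$ are the canonical inertia generators of a connected tame $G/N$-cover of $X-B$. Here $N$ is the normal subgroup generated by the $P_b$. Definition \ref{DS} attaches to each type a set $\CS(P,c)\subset\ZZ$, given by congruences which are read off from the action of $c$ on $P$.

\medskip
\noindent{\bf Theorem \ref{Tgenus}.}
{\it A sufficiently large integer $g$ lies in $\mathfrak p$ if and only if
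$$2g-2=|G|(2g_X-2+|B|)+\sum_{b\in B}[G:P_b\gp{c_b}]\,(s_b-1)$$
for an admissible family $(P_b,c_b)$ and integers $s_b\in\CS(P_b,c_b)$.}
\medskip

For the affine line, admissibility means just that the conjugates of $P$ generate $G$. For example, when $p=2$, the large genera of \'etale $S_5$-covers of $\Aa_k$ are exactly those with $g\equiv1\bmod15$ or $g\equiv21\bmod60$. Recall that $G$ is {\it quasi-$p$} if its $p$-subgroups generate it.

\medskip
\noindent{\bf Corollary \ref{Cdensity}.}
{\it Let $X-B=\Aa_k$ and let $G\neq1$ be quasi-$p$ with Sylow $p$-subgroup $S$. The density of $\mathfrak p$ exists, is rational, and is at least $2/(p[G:S])$. If $G$ is a $p$-group, it equals $2/p$.}
\medskip

This improves the bound of Pries by a factor of at least $|S|/p$, and proves her prediction without assuming that $G$ is abelian. Corollary \ref{Ccond} is the corresponding result for conductors. We give no bound for the finitely many exceptional genera, and we do not determine the conductors with $p$ in the numerator or denominator.

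Moving the last jump of a single cover misses most genera, for two reasons. First, all the jumps must move. Section \ref{S2} shows how to move them and finds exactly which congruences remain. Second, the inertia groups must vary. In the example of $S_5$, the second progression comes only from inertia groups of order $6$. So we must realize every admissible family, with control of its whole filtration (Theorem \ref{Texist}). Even without the filtration, this includes the statement of Abhyankar's inertia conjecture \cite{Ab}; Das \cite{Da} posed a version for general curves. The literature covers special cases \cite{BP,MP,DK,Da}, so we prove what we need in full, in Sections \ref{S3} and \ref{S4}. Section \ref{S5} contains examples.

Several ideas are borrowed. Twisting by Artin--Schreier covers is the Galois action of \cite[Section 2]{Pr}. Local extensions with large prescribed jumps are built in \cite[Appendix 1]{CGH} and \cite{OP}. Runge approximation and reduction from characteristic $0$ are the tools of Raynaud \cite{Ra}, and the passage to the normalizer of a Sylow subgroup follows Harbater \cite{Ha} and Pop \cite{Po}. The convexity argument in Lemma \ref{Lstrong} is the classical one of Dwork and Robba for radii of convergence.

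\section{Galois action on germs and annuli.}\label{S2}

Covers and torsors may be disconnected. A cover with group $D\subset G$ is viewed as a $G$-cover by induction. We fix compatible roots of unity $\zeta_m\in k$. A $p'$-element is an element of order prime to $p$.

\subsection{Congruences for the different.}

Let $(P,c)$ be a type and let $m$ be the order of $c$. A cover has {\it type $(P,c)$} at a point with local parameter $u$ if some point above it has inertia group $I=P\gp c$ and $c(u^{1/m})=\zeta_mu^{1/m}$. Its {\it Swan number} is $s=\sum_{i\ge1}(|I_i|-1)$, where the $I_i$ are the lower ramification groups. Its {\it conductor} is the last jump in the upper numbering. The different has degree $|I|-1+s$. For a connected $G$-cover $Y\to X$ which is \'etale outside $B$, the Riemann--Hurwitz formula becomes
\begin{equation}\label{RH}
2g_Y-2=|G|(2g_X-2+|B|)+\sum_{b\in B}[G:P_b\gp{c_b}]\,(s_b-1).
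\end{equation}

\begin{definition}\label{DS}
Choose a {\it chief series} $P=P_0\supset\dots\supset P_r=1$, that is, a maximal chain of normal subgroups of $P\gp c$ inside $P$. Each $V_i=P_{i-1}/P_i$ is an irreducible $\FF_p[c]$-module on which $P$ acts trivially. Let $q_i=|V_i|$, and let $\Lambda_i$ be the set of $a\in\ZZ$ such that $\zeta_m^a$ is an eigenvalue of $c$ on $V_i$. For $P\ne1$, put
$$\CS(P,c)=\Big\{\sum_{i=1}^r(q_i-1)a_i\ :\ a_i\in\Lambda_i\Big\}\setminus p\ZZ .$$
Put $\CS(1,c)=\{0\}$.
\end{definition}

By the Jordan--H\"older theorem this does not depend on the series. Each $\Lambda_i$ is the preimage of one orbit of multiplication by $p$ on $\ZZ/m$. So if $P\neq1$, then $\CS(P,c)$ is a finite union of residue classes. It lies in $m\ZZ$, because $\zeta_m^{a_i}\in\FF_{q_i}$.

\begin{lemma}\label{Lnec}
The Swan number at a point of type $(P,c)$ lies in $\CS(P,c)$.
\end{lemma}

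\begin{proof}
Assume $P\ne1$. Refine the lower filtration to a chief series, and let $j_i$ be the lower jump at which $V_i$ occurs. Then $s=\sum(q_i-1)|P_i|j_i$. The element $c$ acts on the cotangent space by a scalar $\theta$ with $\theta^{|P|}=\zeta_m$. It acts on $I_j/I_{j+1}\subset k$ by $\theta^j$ \cite[IV, Proposition 9]{Se}. Thus $j_i$ and $|P_i|j_i$ lie in $\Lambda_i$. Finally, $s\equiv-j_r\bmod p$, and $p\nmid j_r$ since $j_r$ is the jump of an Artin--Schreier extension.
\end{proof}

A sequence $n_1<\dots<n_r$ of positive integers is {\it rapid} if $n_i\in\Lambda_i$, $p\nmid n_i$, and each $n_i$ exceeds a bound depending on $n_1,\dots,n_{i-1}$. An assertion about all rapid sequences is meant for a suitable choice of these bounds. Write $d_i=[P:P_{i-1}]$.

\begin{lemma}\label{Lnum}
Whatever the bounds, every sufficiently large $s\in\CS(P,c)$ equals $\sum(q_i-1)d_in_i$ for some rapid sequence.
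\end{lemma}

\begin{proof}
Let $M=m\prod(q_i-1)$ and fix $s_0=\sum(q_i-1)a_i\in\CS(P,c)$. It suffices to treat the large $s\equiv s_0\bmod M|P|$. Choose $n_1,\dots,n_{r-1}$ in turn, beyond their bounds, so that $d_in_i\equiv a_i\bmod M$ and
$$v_p\Big(s_0-\sum_{l\le i}(q_l-1)d_ln_l\Big)=v_p(d_{i+1}).$$
The preceding remainder has valuation $v_p(d_i)<v_p(d_{i+1})$. So this choice is possible by the Chinese remainder theorem, and it forces $p\nmid n_i$.

Now $s-\sum_{l<r}(q_l-1)d_ln_l$ has valuation $v_p(d_r)$ and is congruent to $(q_r-1)a_r$ modulo $M$. It therefore equals $(q_r-1)d_rn_r$, with $p\nmid n_r$ and $d_rn_r\equiv a_r\bmod m$. Thus $n_i\in\Lambda_i$ for all $i$, and $n_r$ is large when $s$ is.
\end{proof}

\subsection{Analytic conventions.}

Let $K=k((t^{\mathbb R}))$ be the field of Hahn series. It is complete and algebraically closed. For real $\epsilon>0$, the $k$-automorphism $t^a\mapsto t^{\epsilon a}$ raises all radii to the power $\epsilon$; we call it {\it rescaling}. Analytic curves over $K$ are Berkovich curves, and torsors on them are finite \'etale.

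A {\it region} is the complement of finitely many disjoint closed discs (at least one) in a smooth projective connected curve. It comes with disjoint open annuli bordering these discs, its {\it ends}. The complement of the ends is the {\it core}. A torsor on a region is called {\it connected} if it is connected over the core. Regions are glued along ends. We freely replace an end by a subannulus, trimming the regions on both sides; this only enlarges their cores. Gluing regions of genus $0$ along a tree gives a curve of genus $0$. A {\it star} is the complement in $\PP_K$ of closed discs of radius $<1$ centered at distinct $k$-points.

A {\it $(P,c)$-torsor} on an annulus with coordinate $u$ is a $P\gp c$-torsor whose quotient by $P$ is the Kummer torsor $z^m=u$, $c(z)=\zeta_mz$. Reversing the orientation replaces $c$ by $c^{-1}$. We use four standard facts.

\begin{itemize}
\item[(A)] A torsor on a punctured projective curve which is algebraic near each puncture is algebraic, by rigid GAGA. A cover over $K$ is defined over a finitely generated $k$-algebra. Specializing at a general $k$-point preserves connectedness, types and ramification filtrations. It also preserves the base curve, branch points, quotient covers and completions, when these are defined over $k$.

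\item[(B)] On an affine or affinoid curve, torsors lift along surjections whose kernel is a $p$-group, since the fundamental group has $p$-cohomological dimension at most $1$. Suppose the kernel $V$ is elementary abelian. Then the lifts of a $\Gamma$-torsor $\bar E$ are the twists of one lift by the equations $y^p-y=f$ with $f\in(V\otimes\CO(\bar E))^\Gamma$. On an affinoid, the twist is trivial if $|f|<1$.

\item[(C)] Let $W$ be an affinoid domain in a smooth projective curve $Z$. Rational functions with poles in a set meeting every component of $Z-W$ are dense in $\CO(W)$ \cite[Section 3.5]{Ra}. Now let $E$ be a torsor on a region and let $W\subset E$ be an affinoid domain. It follows that, after trimming, $\CO(E)$ is dense in $\CO(W)$ if no component of $E-W$ is relatively compact.

\item[(D)] Let $C$ be a $\Gamma$-cover of $\PP_K$. A subtree spanned by finitely many points can be divided into finitely many vertices of type $2$ and open edges, with the following properties. Over the annulus or punctured disc with skeleton an edge $e$, the cover is induced from an $(I_e,c_e)$-torsor, where $I_e$ is the inertia group along $e$. The inertia group $I_v$ at a vertex is a $p$-group, contained in the adjacent $I_e$. On a star around $v$, the cover is induced from an $N_\Gamma(I_v)$-torsor. Its quotient by $I_v$ is the base change of a {\it residual cover} of $\PP_k$, which has type $(I_e/I_v,c_e)$ in the direction $e$. This follows from simultaneous semistable reduction \cite{ABBR} and \cite[Theorem 3.4.1]{Be}.
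\end{itemize}

\subsection{Prescribing all the jumps.}

\begin{proposition}\label{Ppole}
Let $F$ be a $(P,c)$-torsor on a closed annulus $W=\{r_1\le|u|\le r_2\}$, and fix a chief series. For every rapid sequence, $F$ extends to a $P\gp c$-cover of $\PP_K$ which is \'etale over $\Gm$ and has type $(P,c)$ at $u=0$, where $V_i$ occurs at the upper jump $n_i/m$. Its Swan number at $0$ is $\sum(q_i-1)d_in_i$.
\end{proposition}

\begin{proof}
Start with the Kummer cover $z^m=u$, and suppose that $F/P_{i-1}$ has been extended as required. Lift the extension to the group $P\gp c/P_i$ over $\Gm$, using (B). Algebraic sections of a vector bundle on $\Gm$ are dense in its sections over $W$. So after a twist, the lift restricts to $F/P_i$. Let $\sigma_0$ be its conductor at $0$.

Take $n\in\Lambda_i$ with $p\nmid n$ and $n>m\sigma_0$. Identify $V_i$ with $\FF_{q_i}$ so that $c$ acts as $\zeta_m^n$. Twist by
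$$y^{q_i}-y=\varepsilon z^{-n},$$
where $\varepsilon\neq0$ is so small that nothing changes on $W$. Beyond $\sigma_0$, the upper ramification groups of the new cover are those of the twist. They equal $V_i$ up to $n/m$ and are trivial afterwards. The earlier groups therefore contain $V_i$, and are the preimages of those modulo $V_i$. This completes the induction.

By Herbrand's formula, the Swan number is $\sum(|P|-d_i)(n_i-n_{i-1})$ with $n_0=0$. This equals the stated sum.
\end{proof}

\subsection{Prescribing a lift on the ends.}

\begin{proposition}\label{Plift}
Let $R$ be a normal $p$-subgroup of a finite group $D$, and let $\bar E$ be a $D/R$-torsor on a region with ends $A_1,\dots,A_n$. For each $i$, let $R_i\subset R\subset D_i\subset D$ with $R_i$ normal in $D_i$. Suppose that $\bar E|_{A_i}$ is induced from $F_i/R$ for a $D_i$-torsor $F_i$. Assume either that
\begin{itemize}
\item[(a)] $R_1=R$, in which case we call $A_1$ {\em free}; or
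\item[(b)] $\bar E$ is connected and the $D$-conjugates of the $R_i$ generate $R$.
\end{itemize}
Then $\bar E$ lifts to a $D$-torsor which, on each $A_i$, is induced from a lift of $F_i/R_i$ to $D_i$. If $\bar E$ is connected, the lift can be chosen connected.
\end{proposition}

\begin{proof}
First let $R$ be elementary abelian, and put $\Gamma=D/R$. Let $W$ be the union of one closed subannulus of each end and a small disc in the core on which $\bar E$ splits. On this disc prescribe a lift with monodromy $R$; this will give the last assertion. Choose any global lift. It differs from the prescribed lifts on $W$ by some $h\in(R\otimes\CO(\tilde W))^\Gamma$, where $\tilde W\subset\bar E$ is the preimage of $W$. Since $\bar E$ is \'etale, $h$ is a sum of traces ${\rm Tr}(a\otimes\psi)$.

In case (a), (C) lets us approximate each $\psi$ away from $A_1$ by a global function, and this suffices.

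In case (b), we may assume that each $a$ lies in some $R_i$. For such a term, let $C_i=F_i/R$, viewed as an open and closed subset of $\bar E|_{A_i}$. The part of $\bar E-\tilde W$ meeting the preimage of the core is connected, and $C_i$ joins it to an end. By (C), some $\varphi\in\CO(\bar E)$ approximates $\psi$ on $\tilde W-C_i$. Then ${\rm Tr}(a\otimes(\varphi-\psi))$ is a small section plus the trace of $a\otimes\chi$, with $\chi$ supported on $C_i$. This last trace is supported over $A_i$, and its restriction to $C_i$ has coefficients in $R_i$. So twisting by the sum of the ${\rm Tr}(a\otimes\varphi)$ gives the required lift.

In general we use induction on $|R|$. Each nontrivial $R_i$ is normal in $R$, so it contains central elements of $R$ of order $p$. Let $V$ be generated by the $D$-conjugates of all these elements. Solve the problem modulo $V$. On $A_i$, the fibre product of this solution with $F_i/R_i$ is a $D_i/(V\cap R_i)$-torsor. Lift it to $D_i$ by (B), and apply the first case to $V$ and the subgroups $V\cap R_i$.
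\end{proof}

\section{Removing auxiliary branch points.}\label{S3}

The purpose of this section is to construct two kinds of \'etale covers of a disc, in Lemmas \ref{Ltail} and \ref{Lcap}. We first build covers with extra wild branch points, and then remove these points.

\subsection{Spreading wild ramification.}

Let $C$ be a $\Gamma$-cover of $\PP_k$, let $N$ be normal in $\Gamma$, and let $Z\subset\PP(k)$ be finite. An {\it $N$-modification of $C$ relative to $Z$} is a $\Gamma$-cover $C'$ with an isomorphism $C'/N\simeq C/N$ which lifts to an isomorphism of the completions at each point of $Z$. Such a lift converges on a small disc. If $C'$ is defined over $k$, it converges on the whole residue disc.

\begin{lemma}\label{Lstrong}
Suppose $Z$ contains the branch locus of $C$. Let $b_0\in\PP(k)-Z$ and let $z\in N$ have order $p$. There is an $N$-modification $C'$ over $K$, relative to $Z$, whose only branch point outside $Z$ is $b_0$, of type $(\gp z,1)$. Its inertia is nontrivial at the Gauss point, and along each segment from the Gauss point to a wild branch point.
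\end{lemma}

\begin{proof}
The cover $C$ splits on the residue disc $|u|<1$ at $b_0$. Replace it there by $y^p-y=t/u$, which splits for $|u|>|t|$. The result is algebraic by (A). Now apply a discontinuous $k$-automorphism of $K$ taking $t$ to $t^{-1}$. This gives an $N$-modification $C'$ whose completion at $b_0$ is $y^p-y=t^{-1}/u$.

Let $u$ be a coordinate over $k$ vanishing at a wild branch point, and let $0<r\le1$. After extending scalars, regard $u$ as a generic point of radius $r$. Let $e^{-\delta(r)}$ be the largest $\rho\le1$ such that $C'$ splits on the disc $\{u(1+\xi):|\xi|<\rho\}$. By Hensel's lemma, $\delta(r)=0$ if the inertia at the point of radius $r$ is trivial.

We claim that $\delta$ is convex in $\log r$. Take finitely many generators $f$ of the coordinate ring of $C'$ over the unbranched part of the affine $u$-line. Their Taylor series $\sum f_i\xi^i$ have coefficients in the same ring, and
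$$\delta(r)=\max\Big(0,\ \max_f\limsup_i\tfrac1i\log|f_i|_r\Big).$$
Here $|\cdot|_r$ is the maximum over the points above the point of radius $r$. There is no branch point with $0<|u|<1$. So each $\log|f_i|_r$ is convex, as one sees from the characteristic polynomial of $f_i$. The claim follows.

For small $r$, the value $\delta(r)$ can be computed from the completion. For a wild extension $k((\pi))/k((u))$, the factorization $u(\pi')-u(\pi)=({\rm unit})\prod_g(\pi'-g\pi)$ gives $\delta(r)=\sigma\log(1/r)$, where $\sigma>0$ is the conductor. At $b_0$ we get $\delta(r)=\log(|t|^{-1}/r)$. By convexity these formulas are lower bounds for all $r\le1$. So $\delta(r)>0$ for $r<1$, and at $b_0$ also $\delta(1)>0$.
\end{proof}

\begin{lemma}\label{Lprim}
Let $N$ be a normal subgroup of $\Gamma$ of order divisible by $p$, and let $c\in\Gamma$ be a $p'$-element. There is a type $(Q,c')$, with $1\ne Q\subset N$ and $c'\in cN$, which has the following property. For each sign, some $N\gp c$-cover of $\PP_k$ is \'etale over $\Gm$, of type $(1,c^{\pm1})$ at $0$ and of type $(Q,c'^{\mp1})$ at $\infty$.
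\end{lemma}

\begin{proof}
Apply Lemma \ref{Lstrong} to the Kummer cover of type $(1,c)$ at $0$, with $b_0=1$. By (D), a thin annulus $\rho<|u|<1$ carries a $(Q,c')$-torsor with $Q\ne1$. The quotient by $N$ is still the Kummer cover, so $Q\subset N$ and $c'\in cN$. Keep the cover on $|u|<1$, extend it from the annulus to $\infty$ by Proposition \ref{Ppole}, and specialize. For the other sign, pull back by $u\mapsto u^n$, where $p\nmid n$ and $n\equiv-1$ modulo the orders of $c$ and $c'$.
\end{proof}

Two covers of $\PP_k$ can be {\it joined} at points of types $(1,c)$ and $(1,c^{-1})$. One removes a small disc around each point over $K$, glues the Kummer torsors on the two ends, and specializes. The completions at all other points are preserved. By joining with a cover from Lemma \ref{Lprim}, one can change a point of type $(1,c)$ into a point of type $(Q,c')$. The result is an $N$-modification relative to any finite set of other points.

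\subsection{Covers coming from characteristic zero.}

Let $H$ be a finite group. Call a set $\CT$ of $p$-elements of $H$ {\it closed} if it is stable under conjugation and $I^\circ:=I\cap\CT$ is a subgroup for every $p$-subgroup $I$. These sets are the unions of the conjugates of a strongly closed subgroup of a Sylow $p$-subgroup. A {\it $\CT$-point} of a cover is a point of type $(Q,1)$ with $Q\subset\CT$.

Call a $p'$-element $c$ {\it removable} if some $H$-cover of $\PP_K$ has one point of type $(1,c)$ and otherwise only $\CT$-points. By Kummer pullback, this depends only on the conjugacy class of $\gp c$.

\begin{lemma}\label{Lzero}
Let $\CT$ be closed and generate $H$.
\begin{itemize}
\item[(a)] If $\CT$ contains all $p$-elements, then every $p'$-element is removable.
\item[(b)] Otherwise, some $H$-cover of $\PP_K$ is branched only at $\CT$-points, but has an inertia group not contained in $\CT$ at a point of type $2$.
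\end{itemize}
\end{lemma}

\begin{proof}
If $P\subset\CT$, any two $(P,c)$-torsors occur at the two ends of a cover of an annulus branched at just one $\CT$-point. To see this, remove a small disc, apply Proposition \ref{Plift}(a) with the new end free, and fill in the disc by Proposition \ref{Ppole}. Hence $c$ is removable if and only if a given $(P,c)$-torsor extends over a disc with only $\CT$-points.

Consider a connected $H$-cover of $\PP$ in characteristic $0$, marked by its ramification points. Let $Y_0$ be its stable marked reduction, viewed over $K$. We recall its structure from \cite[Section 6]{Ra} and \cite[Section 2.4]{Ra2}. No element exchanges the branches of a node, and $Y_0/H$ is a tree of rational curves. The marked points keep their stabilizers. The stabilizer $D_v$ of a component $Y_v$ acts on it with kernel a $p$-group $I_v$. The $D_v/I_v$-cover $Y_v\to\PP_K$ is ramified only at nodes and marked points.

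Suppose that all $p$-elements having a fixed point on $Y_0$ lie in $\CT$. Lift $Y_v\to\PP_K$ to a $D_v$-torsor $E_v$ outside small discs around the images of the nodes and marked points. If such a point has stabilizer $P_e\gp{c_e}$, the corresponding end carries a $(P_e,c_e)$-torsor with $P_e\subset\CT$. By the first paragraph:
\begin{equation}\label{peel}
\text{if all but one of the $c_e$ on $Y_v$ are removable, so is the last.}
\end{equation}

(a) Assume $c\neq1$. Write $c^{-1}=x_1\cdots x_n$, where the $x_i$ are nontrivial $p$-elements generating $H$. Take a cover in characteristic $0$ with branch cycles $(x_1,\dots,x_n,c)$. Apply (\ref{peel}) to its reduction, working from the leaves of the tree towards the last marked point.

(b) Choose nontrivial $x_1,\dots,x_n\in\CT$, with $n\ge3$, which generate $H$ and such that some $x_1\cdots x_l$ is a $p$-element outside $\CT$. Consider the component of the Hurwitz space in characteristic $0$ containing
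$$(x_1,\dots,x_n,x_n^{-1},\dots,x_1^{-1}).$$
It also contains the Harbater--Mumford tuple $(x_1,x_1^{-1},\dots,x_n,x_n^{-1})$, since braids move an adjacent inverse pair past other entries without changing them. The moduli stack of stable marked curves is proper. So, after an alteration, this family extends to a family of stable marked $H$-curves over a normal integral scheme $\mathcal H$ which is projective over $W(k)$. The special fibre $\mathcal H_k$ is connected.

Let $\mathcal Z\subset\mathcal H$ be the closed set over which some $p$-element outside $\CT$ has a fixed point. Coalescing the first $l$ branch points shows that $\mathcal Z$ is non-empty, so it meets $\mathcal H_k$. Coalescing the $n$ inverse pairs gives a curve on which the stabilizer of each component is trivial or conjugate to some $\gp{x_i}$. The reduction of that curve lies outside $\mathcal Z$. By connectedness, there is a map ${\rm Spec}\,k[[t]]\to\mathcal H_k$ sending the generic point outside $\mathcal Z$ and the closed point into $\mathcal Z$.

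Let $Y_0$ be the generic fibre of this family, over $K$. By (\ref{peel}), all its $c_e$ are removable. Some $p$-element $a\notin\CT$ fixes a point $y$ of the closed fibre. This point is not the limit of a node of $Y_0$, since $a$ would fix that node. So the points reducing to $y$ form an open disc or annulus in one component $Y_v$. The element $a$ preserves this set and each of its ends. Having $p$-power order, it acts trivially on the residue field at points of type $2$ along such an end.

Thus, if the discs removed above are small enough, some inertia group of $E_v$ meets $aI_v$. This coset is disjoint from $\CT$, because $I_v\subset\CT$. Extending $E_v$ over all the discs gives the required cover.
\end{proof}

\subsection{Connecting the auxiliary points.}

Let $\CT\neq\{1\}$ be closed in $H$, and let $T$ be its intersection with a Sylow $p$-subgroup. For a $p$-subgroup $I$, let $M_I$ be the subgroup generated by $N_H(I)\cap\CT$. Call $I$ {\it full} if $I^\circ$ is conjugate to $T$. If $I$ is not full, then $N_H(I)\cap\CT\not\subset I$. Indeed, we may assume that $I$ normalizes $T$, and then $I$ is a proper subgroup of its normalizer in the $p$-group $IT$. We assume:
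\begin{equation}\label{star}
\text{for every $p$-subgroup $I\ne1$, all $p$-elements of $M_I$ lie in $\CT$.}
\end{equation}
Then $I\cap M_I=I^\circ$ for every $I$, and so
\begin{equation}\label{fibre}
N_H(I)/I^\circ=N_H(I)/I\times_{N_H(I)/IM_I}N_H(I)/M_I .
\end{equation}

Suppose an annulus carries an $(I,c)$-torsor given only modulo $I^\circ$. A {\it cap} for it is a disc having this annulus as its end, with an \'etale $H$-torsor which is induced there from a lift of the given torsor.

\begin{proposition}\label{Pconnect}
Assume (\ref{star}). Let $C$ be an $H$-cover of $\PP_K$ branched only at $\CT$-points, except possibly for one distinguished point of type $(T,c)$. Then there is an $N_H(T)/T$-torsor $\bar E$ on a region in $\PP_K$ with the following properties.
\begin{enumerate}
\item If there is a distinguished point, one end carries the Kummer torsor of $c$. Every other end carries an $(I_e,c_e)$-torsor modulo $I_e^\circ=T$ which has a cap.
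\item If some inertia group of $C$ at a point of type $2$ is not contained in $\CT$, then $\bar E$ has nontrivial inertia at some point of type $2$.
\end{enumerate}
\end{proposition}

\begin{proof}
A {\it diagram} is a finite tree of stars $U_v$ and annuli $A_e$, each end of a star being glued to an annulus, with the following data.
\begin{itemize}
\item Each star has a {\it label} $I_v$, which is a $p$-subgroup, and an $N_H(I_v)/I_v^\circ$-torsor $E_v$. The quotient $E_v/I_v$ is the base change of a cover $C_v$ of $\PP_k$.
\item Each annulus has a label $I_e$ and an $(I_e,c_e)$-torsor $E_e$ modulo $I_e^\circ$.
\item Where $A_e$ meets $U_v$, the group $I_v$ is normal in $I_e\gp{c_e}$, and $C_v$ has type $(I_e/I_v,c_e^{\pm1})$, according to the orientation. The resulting reduction of $E_v$ agrees with $E_e$ modulo $I_e^\circ$.
\item Each annulus meeting only one star has a cap, except for a distinguished annulus of type $(T,c)$, if there is one.
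\end{itemize}
Since the diagram is a tree, we may conjugate the data beyond any end in order to match labels.

Apply (D) to a tree containing the branch points of $C$, and the point in (2) if there is one. This gives a diagram. The annuli around the $\CT$-points are capped by trivial torsors, and the other undistinguished outer annuli by $C$ itself. In the situation of (2), some $E_v$ has nontrivial inertia at its Gauss point.

If all the $I_v$ are full, we may take all $I_v^\circ$ and $I_e^\circ$ equal to $T$, and the torsors glue to give $\bar E$. Otherwise, let $n$ be the least order of a label $I_v$ which is not full. Call the stars with such a label of order $n$ {\it low}. We will replace all low stars by stars with labels of larger order. Repeating this finitely often proves the proposition.

For a low star with label $I$, put $\Gamma=N_H(I)/I$ and $\bar M=IM_I/I$. Then $p$ divides $|\bar M|$. By (\ref{fibre}), any $\bar M$-modification $C'$ of $C_v$ gives a new $N_H(I)/I^\circ$-torsor $E'$, namely the fibre product of $C'$ with $E_v/M_I$. It is isomorphic to $E_v$ wherever the isomorphism $C'/\bar M\simeq C_v/\bar M$ lifts.

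{\it Step 1: annuli with $I_e=I_v=I$ joining a low star $U_v$ to a star $U_w$.} By minimality of $n$, we have $I_w=I$.

If $I=1$, join $C_v$ and $C_w$ at the corresponding tame points, and replace $U_v$, $A_e$, $U_w$ by a single star. The completions at the other ends are unchanged, so the new star glues to the rest of the diagram.

If $I\ne1$, use Lemma \ref{Lprim} to change the two tame points into points of types $(Q/I,c')$ and $(Q/I,c'^{-1})$. Here $I\subsetneq Q\subset IM_I$. This changes $C_v$ and $C_w$ by $\bar M$-modifications over $k$, relative to the other ends. Replace $E_v$ and $E_w$ as above. By (\ref{star}), $Q^\circ=Q\cap M_I$, and so $Q=IQ^\circ$. Hence the fibre product of $E_e/M_I$ with the Kummer torsor of $c'$ is a $(Q,c')$-torsor modulo $Q^\circ$. It is compatible with both new stars, and we put it on $A_e$.

After Step 1, every annulus which meets a low star and has the same label is capped.

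{\it Step 2: removing a low star $U_v$.} Choose $z\in N_H(I)\cap\CT$ whose image in $\Gamma$ has order $p$. Apply Lemma \ref{Lstrong} to $C_v$ and $\bar M$, where $Z$ is the set of centers of the ends. After rescaling $C'$, its isomorphisms with $C_v$ near $Z$ converge on discs of radius as close to $1$ as we wish. So $E'$ agrees with $E_v$ on the old ends, once these are trimmed.

Remove a small disc around $b_0$, creating an end with label $J=I\gp z$. We have $J/J^\circ=I/I^\circ$, and this group embeds in $N_H(I)/M_I$. So modulo $J^\circ$, the torsor on this end comes from $E_v$. On the residue disc of $b_0$, the torsor $E_v$ is induced from an $I/I^\circ$-torsor. Lifting it to $I$ gives a cap.

Now subdivide $U_v$ by applying (D) to $C'$ and the tree spanned by $Z\cup\{b_0\}$. Label each piece by the preimage in $N_H(I)$ of its inertia group. Ends which point away from this tree are capped by lifts of $E'$. By Lemma \ref{Lstrong}, the labels strictly contain $I$ at the Gauss point and along every segment leading to a wild branch point of $C'$.

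A segment leading to any other point of $Z$ ends in a capped annulus with label $I$. We absorb it into the cap, as follows. Consider the annulus reaching from just beyond the Gauss point to that cap. It carries an $N_H(I)/I^\circ$-torsor. By Proposition \ref{Plift}(a), with the end near the Gauss point free, this lifts to a torsor which glues to the cap. The union is a larger cap.

All the new stars have labels strictly containing $I$, as required. Finally, both steps keep $E_v/M_I$ when $I\neq1$, and $I/I^\circ$ embeds in $N_H(I)/M_I$. So inertia outside $\CT$ at a Gauss point persists. This gives (2).
\end{proof}

\subsection{Two kinds of \'etale discs.}

\begin{lemma}\label{Ltail}
Let $N\ne1$ be quasi-$p$, with Sylow $p$-subgroup $S$, and let $c\in N_N(S)$ be a $p'$-element. Some \'etale $N$-torsor on a disc is induced on its end from an $(S,c)$-torsor.
\end{lemma}

\begin{proof}
Let $\CT$ consist of all $p$-elements, so that (\ref{star}) holds. By Lemma \ref{Lzero}(a) and Proposition \ref{Ppole}, some cover of $\PP_K$ has one point of type $(S,c)$ and otherwise only $\CT$-points. Apply Proposition \ref{Pconnect}. By Proposition \ref{Plift}(a), with the distinguished end free, $\bar E$ has a lift which glues to all the caps.
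\end{proof}

\begin{lemma}\label{Lcap}
Let $\CT$ be closed in $N$, generate $N$, and omit some $p$-element. There is a $p$-subgroup $Q\subset N$ with $[Q:Q^\circ]=p$ such that every $Q/Q^\circ$-torsor on an annulus has a cap.
\end{lemma}

\begin{proof}
Let $H\subset N$ be minimal among the subgroups which are generated by elements of $\CT$ and contain a $p$-element outside $\CT$. Let $O$ be its largest normal $p$-subgroup. Let $S$ be a Sylow $p$-subgroup of $H$, and put $T=S^\circ$. For $x\in H\cap\CT$ we have $[x,O]\subset O^\circ$. So $O/O^\circ$ is central in $H/O^\circ$.

We claim that $TO\ne S$. Otherwise $S/O^\circ=T/O^\circ\times O/O^\circ$. Transfer the second projection to a homomorphism $H/O^\circ\to O/O^\circ$. It kills $T$, because $\CT$ is closed, so it is trivial. On $O/O^\circ$ it is the $[H:S]$-th power. Hence $O=O^\circ$ and $T=S$, a contradiction.

So the image of $H\cap\CT$ in $H/O$ is closed, generates $H/O$, and omits a $p$-element. Nontrivial $p$-subgroups of $H/O$ have proper normalizers, so minimality of $H$ gives (\ref{star}) for $H/O$. Lemma \ref{Lzero}(b) and Proposition \ref{Pconnect} provide a torsor $\bar E$ with all ends capped and with nontrivial inertia at some point. On a general residue disc $\Delta$ at that point, the monodromy of $\bar E$ is a nontrivial $p$-group.

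Choose a point $\infty\in\Delta$ and make a small annulus around it a free end. Propositions \ref{Plift}(a) and \ref{Ppole} give an $H/O$-cover of $\PP_K$ branched only at $\infty$, with inertia $TO/O$. Lift it to $H/O^\circ$ by (B). The inertia at $\infty$ now lies in $T/O^\circ\times O/O^\circ$. Every abelian $p$-extension of the completion at $\infty$ extends to an \'etale cover of $\Aa_K$, so a central twist removes the second component. Lift once more, to $H$.

We obtain an $H$-cover branched only at $\infty$. On $\Delta-\{\infty\}$ it is induced from a torsor under a $p$-group $J$. The quotient $F$ of this torsor by $J^\circ$ is \'etale and nontrivial on $\Delta$.

Travel from $\infty$ towards the boundary of $\Delta$, and stop at the first point where $F$ has nontrivial decomposition group. By (D), the inertia of $F$ is trivial there. Its residual cover is nontrivial, so it is branched in some direction, which is not that of $\infty$. The open disc $|u|<1$ in that direction carries an \'etale $H$-torsor. Near its boundary, $F$ comes from a nontrivial Galois $p$-extension $L$ of $k((u))$.

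Choose a subgroup of order $p$ in the Galois group of $L$, and let $Q\subset J$ be its preimage. Its fixed field can be written as $k((w))$, with $L$ given by $y^p-y=w^{-j}$ and $p\nmid j$. Pull back by the power series $u=u(w)$. We get an \'etale $H$-torsor on $|w|<1$ which is a cap for $y^p-y=w^{-j}$ on an annulus $\rho<|w|<1$. By rescaling, $\rho$ can be made arbitrarily small.

Finally, take any $Q/Q^\circ$-torsor $y^p-y=f(x)$ on an annulus around $x=0$. By (B), we may assume that $f$ is a Laurent polynomial. Adding a small term $\varepsilon x^{-nj}$ with $n$ large, we may assume that its pole at $0$ has order $nj$. Then $f=h^{-j}$ on a small disc around $0$, where $h$ is $x^n$ times a unit and $|h|<1$. Choose $\rho$ so that $|h|>\rho$ on an end of this disc. Pullback by $w=h(x)$ gives a cap there. Proposition \ref{Plift}(a), applied to the intervening annulus, enlarges it to a cap for the original annulus.
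\end{proof}

\section{Prescribing the Genus of a Cover.}\label{S4}

Recall that $N$ denotes the normal subgroup of $G$ generated by the $P_b$. The family $(P_b,c_b)_{b\in B}$ is admissible if some connected $G/N$-cover of $X$ is \'etale outside $B$ and has type $(1,c_bN)$ at each $b$. If $Y\to X$ is a connected $G$-cover, \'etale outside $B$, then $Y/N$ shows that its types form an admissible family.

\begin{theorem}\label{Texist}
Let $(P_b,c_b)_{b\in B}$ be admissible, and fix a chief series for each type. For all rapid sequences $(n_{b,i})_i$, there is a connected $G$-cover of $X$, \'etale outside $B$, which has type $(P_b,c_b)$ at $b$, and whose $i$-th chief factor there occurs at the upper jump $n_{b,i}/|\gp{c_b}|$. In particular, the Swan numbers at the wild points can be prescribed independently, as any sufficiently large elements of the sets $\CS(P_b,c_b)$.
\end{theorem}

\begin{proof}
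We may assume $N\ne1$. It suffices to construct a connected $G$-torsor on the complement in $X_K$ of small discs around $B$, which is induced from a $(P_b,c_b)$-torsor on the end around $b$. Proposition \ref{Ppole}, (A) and Lemma \ref{Lnum} then finish the proof. Let $S$ be a Sylow $p$-subgroup of $N$, so that $G=N\,N_G(S)$.

{\it Step 1: a tree of regions.} We cover this complement by a tree of regions $U_v$ with a center $o$. Each region has a group $D_v\subset G$, a normal $p$-subgroup $I_v$ of $D_v$, and a $D_v/I_v$-torsor $\bar E_v$. Let $v$ and $w$ be adjacent, with $w$ nearer to the center. We will have
$$I_v\subset I_w\subset D_e=I_w\gp{c_e}\subset D_v\cap D_w .$$
On the common end, both torsors will be induced from $D_e$, and both will be the Kummer torsor of $c_e$ modulo $I_w$. Each region other than $U_o$ has genus $0$, and is placed in a hole of the preceding one by a linear change of coordinate. Except in (iii), all the $\bar E_v$ are connected.

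(i) For $b\in B$, put $(Q_0,c_0)=(P_b,c_b)$. If $Q_i$ is not a Sylow subgroup of $N$, apply Lemma \ref{Lprim} to $c_i$ and the normal subgroup $N_N(Q_i)/Q_i$ of $N_G(Q_i)/Q_i$. A connected component of the resulting cover has type $(1,c_i)$ at $0$ and type $(Q_{i+1}/Q_i,c_{i+1}^{-1})$ at $\infty$. Here $Q_i\subsetneq Q_{i+1}\subset N$ and $c_{i+1}\in c_iN$. Put this component on an annulus around $b$, with $I_v=Q_i$. After conjugation by an element of $N$, this chain of annuli ends with a type $(S,c_b')$, where $c_b'\in c_bN$.

(ii) At the center, $I_o=S$ and $D_o=N_G(S)$. The torsor $\bar E_o$ is the base change of a connected tame $N_G(S)/S$-cover of $X$. It has type $(1,c_b')$ at each $b$, and its other inertia groups lie in $N_N(S)/S$.

To construct it, lift the given $G/N$-cover to characteristic $0$. Lift its monodromy generators to $N_G(S)/S$, using conjugates of the $c_b'$ at the points of $B$. Add branch points, with distinct reductions outside $B$, whose monodromy generates $N_N(S)/S$ and restores the product relation. The kernel $N_N(S)/S$ has order prime to $p$, so this cover has good reduction by Grothendieck's specialization theorem \cite[XIII]{SGA}.

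(iii) At each additional branch point in (ii), insert a disc from Lemma \ref{Ltail}, with $I_v=1$ and $D_v=N$.

(iv) For each subgroup $Q\subset S$, choose a chain $Q=Q_0\trianglelefteq\dots\trianglelefteq Q_r=S$. Starting from the center, attach successive stars at unbranched points, with $(I_v,D_v)=(Q_i,Q_{i+1})$ for $i=r-1,\dots,0$. Each carries a connected \'etale cover of $\Aa_k$, with $\infty$ facing the center. End with a star $v_Q$ for which $I_v=D_v=Q$.

(v) Let $J\subset S$ be any subgroup such that $Q=N_S(J)$ is a Sylow subgroup of $N_N(J)$. Attach a disc to $v_Q$, with $I_v=J$ and with $D_v$ generated by the $p$-elements of $N_N(J)$. It carries a connected \'etale $D_v/J$-cover of $\Aa_k$ whose inertia at $\infty$ lies in $Q/J$. Such a cover exists: every quasi-$p$ group is a quotient of $\pi_1(\Aa_k)$ \cite{Ra}, and a Kummer pullback removes the tame inertia.

{\it Step 2: lifting the torsors.} A {\it state} is a choice of normal subgroups $R_v$ of $D_v$, with $R_v\subset I_v$. It is {\it solvable} if the $\bar E_v$ lift to $D_v/R_v$-torsors, connected whenever $\bar E_v$ is, whose reductions to $D_e$ agree modulo $R_vR_w$ on each common end. We allow finitely many discs in the regions $v_Q$ to be replaced by new leaves, with $I_v=1$, $D_v=N$ and $D_e=Q$.

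The state $(I_v)$ is solvable by construction. We must show that the trivial state is solvable. Consider three moves, each replacing a single group $R=R_v$ by a larger group $R^+$.
\begin{enumerate}
\item $R^+=I_v$, where $U_v$ is the region with the end around some $b\in B$.
\item $R^+$ is generated by $R$ and the $D_v$-conjugates of $R_w\cap I_v$, for a neighbor $w$.
\item $v=v_Q$, $R=Q^\circ$ and $R^+=Q$, where $Q$ is given by Lemma \ref{Lcap} for some $\CT$.
\end{enumerate}
We claim that if the state after a move is solvable, so is the state before it.

Take a solution for the later state. On the end shared by $v$ and a neighbor $w$, the two torsors agree modulo $R^+R_w$. They therefore define a torsor under $D_e/R_e$, where $R_e=R^+\cap RR_w$. Lift it to $D_e/R$ by (B). We apply Proposition \ref{Plift} to $R^+/R\subset D_v/R$ and the subgroups $R_e/R$. Its conclusion is a lift on $U_v$ which agrees with each neighbor modulo $RR_w$.

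For move 1, the end around $b$ is free. For move 2, hypothesis (b) holds, since $R_w\cap I_v\subset R_e$ for the chosen $w$. For move 3, remove a small disc from $U_v$ and declare the new end free. Afterwards, fill it in by a cap from Lemma \ref{Lcap}, which becomes a new leaf. This proves the claim.

{\it Step 3: reaching the state $(I_v)$.} Start from the trivial state and apply moves until none is possible. Put $T=R_o$. Stability under move 2 gives $R_v=T\cap I_v$ for all $v$. By move 1, $T$ contains every $P_b$. It is normal in $N_G(S)$. For each $J$ in (v), the $p$-elements of $N_N(J)$ normalize $T\cap J$.

By Alperin's fusion theorem \cite{Al}, any conjugation in $N$ between elements of $S$ is a composite of conjugations of two kinds: by elements of $N_N(S)$, and within such a subgroup $J$ by $p$-elements of $N_N(J)$. Hence the union $\CT$ of the $N$-conjugates of $T$ is closed, with $S\cap\CT=T$. It is stable under $G=N\,N_G(S)$, so it generates $N$. If $T\neq S$, then Lemma \ref{Lcap} gives a subgroup $Q$, which we may conjugate into $S$, and move 3 applies. Therefore $T=S$, and we have reached the state $(I_v)$.

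Thus the trivial state is solvable, and its torsors glue to a $G$-torsor with the required ends. Its monodromy group contains $N_G(S)$ by (ii), and contains $N$ by the case $J=1$ of (v). So it is connected.
\end{proof}

\begin{theorem}\label{Tgenus}
Let $\mathfrak p$ be the set of genera of the connected $G$-covers of $X$ which are \'etale outside $B$. A sufficiently large integer $g$ lies in $\mathfrak p$ if and only if
$$2g-2=|G|(2g_X-2+|B|)+\sum_{b\in B}[G:P_b\gp{c_b}]\,(s_b-1)$$
for an admissible family $(P_b,c_b)$ and integers $s_b\in\CS(P_b,c_b)$. In particular, $\mathfrak p$ differs by a finite set from a finite union of arithmetic progressions. The same holds for the covers with one fixed admissible family of types.
\end{theorem}

\begin{proof}
Necessity follows from (\ref{RH}) and Lemma \ref{Lnec}.

For sufficiency, note that there are finitely many families, and that those with all $P_b=1$ give finitely many values of $g$. Fix any other admissible family. For each $b$ with $P_b\ne1$, fix one of the finitely many residue classes making up $\CS(P_b,c_b)$. As the $s_b$ range over these classes, $g$ ranges over a two-sided arithmetic progression. The coefficients $[G:P_b\gp{c_b}]$ are positive. So every sufficiently large term of the progression is attained with all these $s_b$ beyond any given bound. Theorem \ref{Texist} then provides the cover.
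\end{proof}

The affine line has no nontrivial connected tame covers. So for $X-B=\Aa_k$, a type $(P,c)$ is admissible exactly when the conjugates of $P$ generate $G$. The large genera are then the solutions of
\begin{equation}\label{line}
2g-2=-|G|+[G:P\gp c]\,(s-1),\qquad s\in\CS(P,c).
\end{equation}

\begin{corollary}\label{Cdensity}
Let $X-B=\Aa_k$ and let $G\ne1$ be quasi-$p$ with Sylow $p$-subgroup $S$. The density of $\mathfrak p$ exists, is rational, and is at least $2/(p[G:S])$. If $G$ is a $p$-group, it equals $2/p$. In that case a large integer $g$ lies in $\mathfrak p$ if and only if $g=(p-1)(j-1)/2$ with $p\nmid j$.
\end{corollary}

\begin{proof}
Existence and rationality follow from Theorem \ref{Tgenus}. We have $\CS(S,1)=(p-1)\ZZ\setminus p\ZZ$. By (\ref{line}), the type $(S,1)$ contributes a set of density
$$\Big(1-\frac1p\Big)\frac2{(p-1)[G:S]}=\frac2{p[G:S]}.$$
For a $p$-group this is the only admissible type, and $2g=s-(|G|-1)$. The conditions become $(p-1)\mid2g$ and $2g\not\equiv1\bmod p$.
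\end{proof}

Let $\mathcal D$ be the set of orders of the automorphisms $c|_V$. Here $(P,c)$ ranges over the types such that the conjugates of $P$ generate $G$, and $V\subset P$ ranges over the minimal normal subgroups of $P\gp c$.

\begin{corollary}\label{Ccond}
Let $G\ne1$ be quasi-$p$. The prime-to-$p$ part of the denominator of the conductor of a connected \'etale $G$-cover of $\Aa_k$ lies in $\mathcal D$. Conversely, every sufficiently large reduced fraction $n/d$ with $d\in\mathcal D$ and $p\nmid n$ is the conductor of such a cover.
\end{corollary}

\begin{proof}
Let $j$ be the last lower jump. The conductor is $(s+j)/(m|P|)$, and $m\mid s$. So the prime-to-$p$ part of its denominator is $m/\gcd(m,j)$. This is the order of $c$ on any minimal normal subgroup inside $I_j$.

Conversely, let $c|_V$ have order $d$. Replace $c$ by a generator of $\gp c$ which has the eigenvalue $\zeta_d^n$ on $V$. Apply Theorem \ref{Texist} to a chief series ending with $V$, with $n_r=nm/d$. Only finitely many types and series are involved.
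\end{proof}

The case $d=1$ is \cite[Corollary 3.3]{Pr}. Corollary \ref{Ccond} answers the prime-to-$p$ part of the question in \cite{HOPS} about the denominators of conductors.

\section{Examples: covers of the affine line.}\label{S5}

\begin{example}
Let $G$ be quasi-$p$ with $|S|=p$. For a $p'$-element $c\in N_G(S)$, let $m$ be its order and let $e$ be the order of its action on $S$. Then $s=(p-1)a$ with $p\nmid a$, where $c$ acts on $S$ as $\zeta_m^a$. The generators of $\gp c$ give $\varphi(e)$ classes of $a$ modulo $m$, where $\varphi$ is Euler's function.

By (\ref{line}), the genus determines the reduced fraction $(s-1)/m$, and hence both $m$ and $a$. Each class of $a$ contributes density $2/|G|$. So the density of $\mathfrak p$ is exactly
$$\frac2{|G|}\sum_{(m,e)}\varphi(e),$$
where the sum is over the distinct pairs $(m,e)$ which occur.

For $G={\rm PSL}_2(\FF_p)$ with $p\ge5$, the pairs are $(e,e)$ with $e\mid(p-1)/2$. The density is $2/(p(p+1))$.
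\end{example}

\begin{example}
Let $p=2$ and $G=S_5$. A type is admissible if and only if $P$ contains an odd permutation. If $c=1$, then $s$ is any odd integer, and (\ref{line}) gives $g\equiv1\bmod15$. A Sylow subgroup gives this whole class.

Up to conjugation, the only other admissible type is $P=\gp{(12)}$, $c=(345)$. Here $s\equiv3\bmod6$ and $g=10s-69$. So a large integer $g$ is the genus of a connected \'etale $S_5$-cover of $\Aa_k$ if and only if
$$g\equiv1\bmod15\qquad\text{or}\qquad g\equiv21\bmod60 .$$
The density is $1/12$, while the bound in \cite{Pr} is $1/60$.
\end{example}

\begin{thebibliography}{99}

\bibitem{Ab} S. S. Abhyankar, Resolution of singularities and modular Galois theory, {\it Bull. Amer. Math. Soc.} 38 (2001).

\bibitem{Al} J. L. Alperin, Sylow intersections and fusion, {\it J. Algebra} 6 (1967).

\bibitem{ABBR} O. Amini, M. Baker, E. Brugall\'e and J. Rabinoff, Lifting harmonic morphisms I: metrized complexes and Berkovich skeleta, {\it Res. Math. Sci.} 2 (2015).

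\bibitem{Be} V. Berkovich, \'Etale cohomology for non-Archimedean analytic spaces, {\it Publ. Math. IH\'ES} 78 (1993).

\bibitem{BP} I. Bouw and R. Pries, Rigidity, reduction, and ramification, {\it Math. Ann.} 326 (2003).

\bibitem{CGH} T. Chinburg, R. Guralnick and D. Harbater, The local lifting problem for actions of finite groups on curves, arXiv:0903.0293.

\bibitem{Da} S. Das, On the Inertia Conjecture and its generalizations, arXiv:2002.04934.

\bibitem{DK} S. Das and M. Kumar, On the inertia conjecture for alternating group covers, arXiv:1711.07756.

\bibitem{SGA} A. Grothendieck, {\it Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Ha} D. Harbater, Abhyankar's conjecture on Galois groups over curves, {\it Invent. Math.} 117 (1994).

\bibitem{HOPS} D. Harbater, A. Obus, R. Pries and K. Stevenson, Abhyankar's conjectures in Galois theory: current status and future directions, {\it Bull. Amer. Math. Soc.} 55 (2018).

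\bibitem{Ku} R. Kulkarni, Symmetries of surfaces, {\it Topology} 26 (1987).

\bibitem{KM} M. Kumar and P. Mandal, The minimum genus of Galois covers of curves, arXiv:2606.10638.

\bibitem{MP} J. Muskat and R. Pries, Alternating group covers of the affine line, arXiv:0908.2140.

\bibitem{OP} A. Obus and R. Pries, Wild cyclic-by-tame extensions, arXiv:0807.4790.

\bibitem{Po} F. Pop, \'Etale Galois covers of affine smooth curves, {\it Invent. Math.} 120 (1995).

\bibitem{Pr} R. Pries, Wildly ramified covers with large genus, {\it J. Number Theory} 119 (2006); numbering as in arXiv:math/0507274.

\bibitem{Ra} M. Raynaud, Rev\^etements de la droite affine en caract\'eristique $p>0$ et conjecture d'Abhyankar, {\it Invent. Math.} 116 (1994).

\bibitem{Ra2} M. Raynaud, Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$, {\it Ann. Sci. \'Ecole Norm. Sup.} 32 (1999).

\bibitem{Se} J.-P. Serre, {\it Local Fields}, Graduate Texts in Math. 67, Springer, 1979.

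\end{thebibliography}

\end{document}
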